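\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\partial}
\newcommand{\env}{\mathcal{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fk}{\mathfrak{k}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Uniqueness for the inverse problem of the wave equation on locally
stationary spacetimes and rotating black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a smooth globally hyperbolic Lorentzian metric from
linear waves that are produced and observed in an arbitrary open set. We prove
uniqueness in the timelike envelope of that set for all spacetimes in which each
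point has a neighborhood with a timelike Killing field. These fields need not fit
together globally, and the fields of the two spacetimes being compared need not
be related. In particular, measurements near one stationary observer determine
the whole exterior of a stationary axisymmetric black hole with timelike symmetry
orbits, through the ergoregion and up to the horizon. No field equation,
analyticity, or condition on geodesics is assumed.
\end{abstract}

{\bf Keywords.} Lorentzian Calder\'on problem; uniqueness; ergoregion; unique
continuation.\\

{\bf MSC(2020):} 35R30, 35L05, 53C50, 83C57

\section{Introduction}\label{introduction}

The Lorentzian Calder\'on problem asks whether a spacetime can be recovered from
the response of its linear wave equation to sources placed in an accessible
region. The data may be a Dirichlet-to-Neumann map or, as here, a local
source-to-solution map. Uniqueness means that two spacetimes with the same data
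are isometric in the region which the measurements can explore.

For metrics $-dt^2+g_0(x)$ the problem was solved by the Boundary Control method
\cite{B}, \cite{BK}, combined with the unique continuation theorem of Tataru
\cite{T}; see also \cite{KKL}, \cite{HLOS}. Eskin treated general time
independent metrics for which $\pr_t$ is everywhere timelike \cite{E1}, and later
metrics analytic in time that satisfy a geometric control condition \cite{E3}.
Without such structure, a potential can be recovered under curvature bounds
\cite{AFO}, and the Minkowski metric is known to be rigid \cite{ORS}. Some
hypothesis is necessary, as the examples in \cite{OS} show. For nonlinear
equations much more is known, starting with \cite{KLU}, but those methods depend
on the interaction of waves.

Rotating black holes fall outside these linear results. Their stationary Killing
field becomes spacelike in an \emph{ergoregion}, which lies outside the horizon
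and is visible to distant observers. There the conserved energy is indefinite,
and the equation at a fixed frequency is not elliptic. Thus both ingredients of
the Boundary Control method are lost. Trapped light rays also rule out geometric
control. Eskin \cite{E2} showed that the data determine a stationary metric up to
the boundary of the ergoregion. In two space dimensions, the location of the
horizon is studied in \cite{EH}. Within explicit families such as
Kerr--Newman--de Sitter, the parameters can be found from scattering data
\cite{DN}. To our knowledge, the recovery of an unknown smooth metric inside the
ergoregion of a rotating black hole has remained open.

We solve this problem for stationary axisymmetric spacetimes with timelike
symmetry orbits, as a consequence of a result for all locally stationary
spacetimes. The strategy comes from the work of C\^arstea, Nakamura and Oksanen
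\cite{CNO} on piecewise homogeneous elasticity, which draws on \cite{KOP}. Their
argument alternates two steps. First, short time data determine the coefficients
in one subdomain. Second, the Green's function is carried into that subdomain by
applying unique continuation to each of its variables, so that the first step can
be repeated further inside. The only object passed from one subdomain to the next
is the Green's function. We exploit this by \emph{using a different time
translation in each subdomain}. Near any point of a Kerr ergoregion, for example,
a suitable corotating Killing field is timelike.

The main new difficulty lies in the first step. The data give the energy of a
wave with respect to a known timelike Killing field. The two spacetimes may,
however, be stationary with respect to different fields, and nothing says at the
outset that the two energies are comparable. We prove that they are, by studying
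the Lie algebra of all infinitesimal symmetries of the data. The isometry is then
obtained from the support of a propagator which has one variable in each
spacetime.

The same geometry describes sound in an axisymmetric vortex or in a shear flow.
An ergoregion is then a region where the flow is supersonic, so the results also
concern imaging through such regions.

In the rest of Section \ref{introduction} we set up the problem and state the two
main theorems. Section \ref{local} contains the local determination of the
metric, and Section \ref{inner} the continuation of the Green's function. The two
are combined in Section \ref{proof}. Appendix \ref{app} lists the standard facts
from Lorentzian geometry that we use.

\subsection{Preliminaries}

A \emph{spacetime} $(M,g)$ is a connected, time oriented, globally hyperbolic
smooth Lorentzian manifold without boundary, of signature $(-,+,\dots,+)$ and
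dimension $1+n$, $n\ge2$. We write $I^\pm$, $J^\pm$ for chronological and causal
futures and pasts, $a\ll b$ for $b\in I^+(a)$, and $I(a,b)=I^+(a)\cap I^-(b)$.

We call $M$ \emph{locally stationary} if every point has a neighborhood on which
there is a timelike Killing field. Every point then has an \emph{admissible}
neighborhood $U$. By this we mean that $U$ is open, causally convex, and
relatively compact in a convex normal neighborhood with coordinates
$(t,z)\in\R\times\R^n$, in which $K=\pr_t$ is a future directed timelike Killing
field and the level sets of $t$ are spacelike.

An \emph{arc} is a smooth future directed timelike curve
$\mu:[\alpha,\beta]\to M$. We write $\mu^\circ=\mu((\alpha,\beta))$ and
$D(\mu)=I(\mu(\alpha),\mu(\beta))$. Two arcs are \emph{homotopic} if they are
joined by a smooth family of arcs with fixed end points. For an open set
$W\subset M$ let $W^{(0)}=W$, and let $W^{(k+1)}$ be the union of $W^{(k)}$ and
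all arcs homotopic to an arc in $W^{(k)}$. These sets are open, since being
timelike is an open condition. The \emph{timelike envelope} of $W$ is
\begin{equation}
\env(W)=\bigcup_{k\ge0}W^{(k)} .
\end{equation}
This notion comes from the timelike tube theorem of quantum field theory, see
\cite{Bo}, \cite{SW}.

\subsection{The forward problem and local data}

Let $P=-\Box_g$, so that $P=\pr_t^2-\Delta$ in Minkowski space. For
$f\in C_0^\infty(M)$ there are unique smooth solutions $G^\pm f$ of $Pu=f$
supported in $J^\pm(\supp f)$. The operators $G^+$ and $G^-$ are transposes of
each other with respect to the volume measure, and they extend to compactly
supported distributions. On a causally convex open set they restrict to the Green
operators of that set. See \cite{BGP} for these facts. We put
\begin{equation}
E=G^+-G^-,\qquad B(f,h)=\int_M f\,Eh\;dV_g .
\end{equation}
Then $PEf=EPf=0$, and $B$ is antisymmetric. All functions are real valued. The
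\emph{source-to-solution map} of an open set $W$ is
\begin{equation}
L_Wf=(G^+f)|_W,\qquad f\in C_0^\infty(W).
\end{equation}

For $f$ supported in an admissible set and $k=0,1,\dots$, let $\|f\|_k$ be the
$H^{k+1}\times H^k$ norm of the Cauchy data of $Ef$ on a fixed smooth spacelike
Cauchy hypersurface of $M$. These are seminorms, which vanish when $f=P\psi$ with
$\psi\in C_0^\infty$. By the usual energy estimates they control $Ef$ in
$C^\infty$, and $\|f\|_0$ controls its $H^1$ norm on compact pieces of spacelike
hypersurfaces. If $f$ is supported in a fixed compact subset of a causally convex
open set $D$, then any smooth spacelike Cauchy hypersurface of $D$ gives
equivalent seminorms.

Throughout, $\lesssim$ and $\simeq$ denote inequalities whose constants may
depend on $k$, on the vector fields involved, and on a compact set containing the
supports of the sources.

\subsection{Main results}

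Let $(M_j,g_j)$, $j=1,2$, be spacetimes, $W_j\subset M_j$ nonempty open sets, and
$\iota:W_1\to W_2$ a diffeomorphism. We say that \emph{the data agree} if
\begin{equation}\label{data}
\iota^*L_{W_2}\iota_*f=L_{W_1}f,\qquad f\in C_0^\infty(W_1),
\end{equation}
where $\iota_*f=f\circ\iota^{-1}$ and $\iota^*u=u\circ\iota$.

\begin{thm}\label{main-thm}
Suppose that $M_1$ and $M_2$ are locally stationary and that the data agree. Then
$\iota$ extends to an isometry of $\env(W_1)$ onto $\env(W_2)$.
\end{thm}

\begin{remark}
The set $W_1$ may be a thin neighborhood of a single arc, so this is a finite
time result. If $g=-dt^2+g_0$ with $g_0$ complete and $W=(-T,T)\times\omega$,
then $\env(W)=\{|t|+d_{g_0}(x,\omega)<T\}$, the optimal region known from the
Boundary Control method. In general $\env(W)$ can be smaller than
$I^+(W)\cap I^-(W)$, and we claim nothing about the difference.
\end{remark}

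We say that $M$ has \emph{timelike symmetry orbits} if it carries a finite
dimensional space $\fk$ of complete, mutually commuting Killing fields such that
at each point some element of $\fk$ is timelike. A \emph{stationary observer} is
a complete timelike integral curve of an element of $\fk$.

\begin{thm}\label{thm-bh}
Suppose that $M_1$ and $M_2$ have timelike symmetry orbits and that each $W_j$
contains a stationary observer.
\begin{itemize}
\item[(i)] If the data agree, then $\iota$ extends to an isometry of $M_1$ onto
$M_2$.
\item[(ii)] Let $V_1\subset V_2\subset\cdots$ be open sets with union $W_1$, and
let $C\subset M_1$ be compact. There is an $N$, independent of $M_2$, such that
if the data agree on $V_N$, then $\iota|_{V_N}$ extends to an isometric embedding
of a neighborhood of $C\cup V_N$ in $M_2$.
\end{itemize}
\end{thm}

\begin{remark}
For a stationary axisymmetric black hole we take $M$ to be the domain of outer
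communication, and $\fk$ to be spanned by time translation and rotation. In the
Kerr exterior $r>r_+$, in Boyer--Lindquist notation, the field
$\pr_t+a(r_0^2+a^2)^{-1}\pr_\phi$ has squared length
$-\Delta\rho^2(r^2+a^2)^{-2}<0$ on $r=r_0$. So the symmetry orbits are timelike,
although for $a\neq0$ no single Killing field is timelike everywhere. The same
property holds for circular stationary axisymmetric black holes under standard
global hypotheses, see \cite{Car}, \cite{CC}. The conclusion cannot be extended
behind a horizon, because $L_W$ depends only on the metric in
$I^+(W)\cap I^-(W)$.
\end{remark}

\begin{remark}
We do not assume that $\iota$ relates $\fk_1$ to $\fk_2$, or that these spaces
have the same dimension. On the other hand, a stationary metric with no
additional local symmetry in its ergoregion is not locally stationary there, and
that case is not covered.
\end{remark}

\section{Local determination}\label{local}

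In this section $U_j\subset M_j$ are admissible sets and $\mu$ is an arc in
$U_1$. We suppose that $F$ is a time orientation preserving isometry from a
neighborhood of $\mu$ in $U_1$ onto an open subset of $U_2$. A bar denotes the
image under $F$, and we write $D_1=D(\mu)$, $D_2=D(\bar\mu)$. We fix a connected
open set $X$ in the domain of $F$ with $\mu^\circ\subset X\subset D_1$ and
$F(X)\subset D_2$, and assume that
\begin{equation}\label{E-equal}
F^*E_2F_*f=E_1f\quad\text{in }X,\qquad f\in C_0^\infty(X).
\end{equation}

\begin{prop}\label{local-prop}
Under these assumptions there is an isometry $\Phi:D_1\to D_2$ which equals $F$
near $\mu^\circ$.
\end{prop}

We rely on the following theorem of Tataru \cite{T}; see also \cite{H},
\cite{RZ}.

\begin{prop}\label{tataru}
Let $g$ be a smooth Lorentzian metric whose coefficients in coordinates $(t,z)$
do not depend on $t$, and let $\pr_t$ be timelike. If a smooth solution of $Pu=0$
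vanishes on one side of a smooth timelike hypersurface near one of its points,
then it vanishes in a neighborhood of that point.
\end{prop}

The first lemma is a local timelike tube theorem (compare \cite{SW}), in a form
that allows point sources.

\begin{lem}\label{ucp}
Let $\nu$ be an arc in an admissible set and $u\in\mathcal D'(D(\nu))$. If $Pu$
is a finite linear combination of Dirac masses and $u$ vanishes near $\nu^\circ$,
then $u=0$.
\end{lem}

\begin{proof}
Let $x\in D(\nu)$ have a $t$ coordinate different from those of the masses.
Choose $a,b\in\nu^\circ$ with $a\ll x\ll b$. A piecewise smooth timelike curve
from $a$ to $b$ can be deformed to the geodesic from $a$ to $b$, by replacing
longer and longer initial segments with geodesics. Apply this to $\nu$ and to the
broken geodesic through $x$. We get a continuous family of uniformly timelike
curves $z=c_s(t)$, $0\le s\le1$, in $D(\nu)$, which starts with a piece of $\nu$
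and ends with a curve through $x$.

At each point the set of $v\in\R^n$ for which $(1,v)$ is timelike is convex.
After mollifying in $(s,t)$ and making a small correction, we may therefore
assume that the family is smooth and timelike, that $c_0$ and all end points lie
outside $\supp u$, and that $c_1$ passes through $x$. Now add $(t-t(x))v$ to
$c_s(t)$, with $v$ small. The values of $v$ for which some curve meets a given
mass lie on a smooth curve in $\R^n$. As $n\ge2$, we can choose $v$ so that all
masses are avoided.

For small $\epsilon>0$ the tubes $Q_s=\{|z-c_s(t)|\le\epsilon\}$ avoid the masses
and lie in $D(\nu)$. Their lateral boundaries are ruled by timelike curves, hence
are timelike. Also, $Q_0$ and all end discs are disjoint from $\supp u$. We may
assume that $u$ is smooth near the tubes. Indeed, a mollification of $u$ in $t$
is a solution whose wave front set consists of null covectors annihilating
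$\pr_t$, and there are none. If $s$ were the first parameter for which $Q_s$
meets $\supp u$, the contact would occur on the lateral boundary, with $u=0$
inside. This contradicts Proposition \ref{tataru}. Hence $u=0$ near $x$.

Thus $u$ is supported in finitely many level sets of $t$, and these are
noncharacteristic. If $u$ had transversal order $\ell\ge0$ somewhere on such a
set, then $Pu$ would have transversal order $\ell+2$ there. Dirac masses have
order zero, so $u=0$.
\end{proof}

\begin{lem}\label{energy}
Let $\nu$ be an arc in an admissible set, and $Z$ a Killing field on $D=D(\nu)$.
For $f,h\in C_0^\infty(D)$,
\begin{equation}\label{energy-1}
B(Zf,h)=-B(f,Zh),\quad |B(f,Zh)|\lesssim\|f\|_0\|h\|_0,\quad
\|Zf\|_k\lesssim\|f\|_{k+1}.
\end{equation}
If $Z$ is future directed and timelike on $D$, then $B(f,Zf)\ge0$ and
\begin{equation}\label{energy-2}
\sum_{i=0}^kB(Z^if,Z^{i+1}f)\simeq\|f\|_k^2 .
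\end{equation}
\end{lem}

\begin{proof}
The field $Z$ is divergence free and commutes with $P$, hence with $G^\pm$ in
$D$. This gives the first and third assertions of \eqref{energy-1}. Let $\Sigma$
be a smooth spacelike Cauchy hypersurface of $D$ with future unit normal $N$. The
divergence theorem for the energy current of $Z$ gives, with $u=Ef$ and $v=Eh$,
\begin{equation}
B(f,Zh)=\int_\Sigma\big(Zu\,Nv+Zv\,Nu-g(Z,N)\,g^{-1}(du,dv)\big)\,dS .
\end{equation}
This proves the second assertion. If $Z$ is future directed and timelike, the
integrand for $u=v$ is positive definite in $du$. The hypersurface $\Sigma$ is
connected. It is not compact, because $z$ immerses it in $\R^n$. So the
Poincar\'e inequality holds for functions supported in a fixed compact subset of
$\Sigma$, and \eqref{energy-2} follows for $k=0$. In coordinates where $Z=\pr_t$
and $\Sigma=\{t=0\}$, the part of $P$ with no $t$ derivatives is elliptic.
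Elliptic estimates and induction then give \eqref{energy-2} for all $k$.
\end{proof}

Next we prove Proposition \ref{local-prop} under an additional bound. This step
plays the role of the Boundary Control method. The use of light arrival times as
coordinates is in the spirit of \cite{KLU}.

\begin{lem}\label{bounded}
The conclusion of Proposition \ref{local-prop} holds if, for every $k$,
\begin{equation}\label{bound}
\|f\|_k\lesssim\|F_*f\|_k,\qquad f\in C_0^\infty(X),
\end{equation}
where the left side is computed in $M_1$ and the right side in $M_2$.
\end{lem}

\begin{proof}
\emph{Step 1: the map $\Phi$.} For $x\in D_1$ put
\[
t^+(x)=\min\{s:\mu(s)\in J^+(x)\},\qquad t^-(x)=\max\{s:\mu(s)\in J^-(x)\}.
\]
Off $\mu$ we have $t^-<t^+$, and both functions are smooth by the implicit
function theorem. Their differentials are null covectors, associated with the
null geodesics from $\mu(t^-)$ to $x$ and from $x$ to $\mu(t^+)$. They are
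independent, since otherwise $\mu(t^-)$ and $\mu(t^+)$ would be joined by an
unbroken null geodesic. Consequently, along a past directed null geodesic issuing
from $\mu(s)$, we have $t^+=s$, while $t^-$ decreases with nonzero derivative.

It follows that $t^-(x)$, $t^+(x)$ and the direction at $\mu(t^+(x))$ of the null
geodesic from $x$ are smooth coordinates on $D_1\setminus\mu$. They range over
all $\alpha<t^-<t^+<\beta$ and all null directions. The same construction applies
to $\bar\mu$ and $D_2$, where we use the same notation. Let $\Phi(x)$ be the
point with the same coordinates as $x$, directions being identified by $dF$. Near
$\mu^\circ$ the null geodesics involved are short and lie in $X$, so $\Phi=F$
there. Hence $\Phi$ extends to a diffeomorphism $D_1\to D_2$. It preserves the
level sets $\Sigma_c=\{t^++t^-=c\}$. In both spacetimes these are acausal, and
they are smooth and spacelike off the arc.

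\emph{Step 2: transferring waves.} Let $\varphi\in C_0^\infty(D_2)$. Choose a
subarc $\mu'\subset\mu^\circ$ with $\supp\varphi\subset D(\bar\mu')$, and an open
set $X'$ with $\mu'\subset X'\Subset X$. We claim that there are
$f_i\in C_0^\infty(X')$ with $\|F_*f_i-\varphi\|_k\to0$ for all $k$. A linear
functional on $C_0^\infty(U_2)$ that is bounded by some $\|\cdot\|_k$ is a
distribution solving $P_2v=0$. If it vanishes on $F(X')$, then it vanishes on
$D(\bar\mu')$ by Lemma \ref{ucp}. The claim follows from the Hahn--Banach
theorem.

By \eqref{bound}, $E_1f_i$ converges in $C^\infty(M_1)$ to a solution $R\varphi$,
which does not depend on the choices made. The map $R$ is linear, and the
$H^{k+1}\times H^k$ norm of the Cauchy data of $R\varphi$ is
$\lesssim\|\varphi\|_k$. Moreover, by \eqref{E-equal},
\begin{equation}\label{R-on-X}
R\varphi=F^*E_2\varphi\ \text{ in }X,\qquad
RF_*f=E_1f\ \text{ for }f\in C_0^\infty(X).
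\end{equation}
For $x\in D_1\setminus\mu$ define $v_x\in\mathcal D'(D_2)$ by
$v_x(\varphi)=(R\varphi)(x)$. Then $P_2v_x=0$, and $F^*v_x=-E_1\delta_x$ in $X$.

\emph{Step 3: the support of $v_x$.} We show that
\begin{equation}\label{point}
\supp v_x\cap\Sigma_c\subset\{\Phi(x)\},\qquad c=t^+(x)+t^-(x).
\end{equation}
Put $a=\mu(t^-(x))$ and $b=\mu(t^+(x))$. If $a'\in\pr J^-(x)$ is close to $a$ and
$b'\in\pr J^+(x)$ is close to $b$, then
\begin{align}
\supp v_x&\cap I^+(\bar a')\cap I^-(\bar b')=\emptyset,\label{inside}\\
\supp v_x&\subset J^+(\bar a')\cup J^-(\bar b').\label{outside}
\end{align}
To see this, perturb $\mu$ to an arc $\nu\subset X$ from $a'$ to $b'$. No point
of $\nu^\circ$ is causally related to $x$, since otherwise $a'\ll x$ or
$x\ll b'$. So $v_x$ vanishes near $\bar\nu^\circ$, and Lemma \ref{ucp} in $M_2$
gives \eqref{inside}. Next extend $\nu$ slightly within $X$ to an arc $\nu_1$
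from $a_1$ to $b_1$, so that $x\in D(\nu_1)$. If $\supp\varphi$ is disjoint from
$J^+(\bar a_1)\cup J^-(\bar b_1)$, then $E_2\varphi$ vanishes near $\bar\nu_1$.
By \eqref{R-on-X} and Lemma \ref{ucp} in $M_1$, we get $(R\varphi)(x)=0$. Letting
$a_1\to a'$ and $b_1\to b'$ proves \eqref{outside}.

Taking $a'=a$ and $b'=b$, we see that $\supp v_x\cap\Sigma_c$ is contained in the
sphere
\[
S=\{w\in D_2:\ t^+(w)=t^+(x),\ t^-(w)=t^-(x)\}.
\]
Let $\gamma^+$ be the null geodesic through $\bar b$ which continues the image
under $F$ of the end of the segment from $x$ to $b$. Define $\gamma^-$ through
$\bar a$ in the same way, from the segment joining $a$ to $x$. Then $\gamma^+$
meets $S$ only at $y=\Phi(x)$, and $\gamma^-$ meets $S$ at a single point $y'$.
Fix $a'\ne a$ on the segment from $a$ to $x$ and $b'\neq b$ on the segment from
$x$ to $b$, close to $a$ and $b$ respectively. If $w\in S\cap J^-(\bar b')$, then
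the causal curve from $w$ through $\bar b'$ to $\bar b$ is an unbroken null
geodesic, because $w\notin I^-(\bar b)$. Hence $w=y$. Arguing likewise at
$\bar a$, we obtain
\begin{equation}\label{two-points}
S\cap J^-(\bar b')\subset\{y\},\qquad S\cap J^+(\bar a')\subset\{y'\}.
\end{equation}
By \eqref{outside}, $\supp v_x\cap S\subset\{y,y'\}$.

It remains to prove that $y=y'$. The wave front set of $E_1\delta_x$ contains all
null bicharacteristics issuing from $x$, and singularities of $v_x$ propagate
along null bicharacteristics \cite{DH}. So the open segment $\sigma$ of
$\gamma^+$ between $y$ and $\bar b$ lies in $\supp v_x$. It also lies in
$I^+(\bar a)$. As $n\ge2$, there is $b''\in\pr J^+(x)$ close to $b$ with
$\bar b''\notin\gamma^+$. By \eqref{inside}, applied to $a$ and $b''$, the
segment $\sigma$ does not meet $I^-(\bar b'')$. It does not meet $J^-(\bar b'')$
either. Otherwise an earlier point of $\sigma$ would be joined to $\bar b''$ by a
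causal curve with a corner, and would lie in $I^-(\bar b'')$. Now
\eqref{outside}, applied to $a'$ and $b''$, gives $\sigma\subset J^+(\bar a')$.
Hence $y\in J^+(\bar a')$, and $y=y'$ by \eqref{two-points}. This proves
\eqref{point}.

\emph{Step 4: $\Phi$ is an isometry.} Fix $x_0\in D_1\setminus\mu$. Choose a
small neighborhood $V$ of $\Phi(x_0)$ that lies in the domain of dependence of
$\Sigma_c\setminus\bar\mu$ for all $c$ near $c_0=t^+(x_0)+t^-(x_0)$. Let
$h=(h_0,h_1)$ be smooth Cauchy data compactly supported in $\Sigma_c\cap V$, and
let $u$ be the corresponding solution near $\Sigma_c$. Put $\varphi=P_2(\chi u)$,
where $\chi$ is a function of $t^++t^-$ that changes from $0$ to $1$ close to
$\Sigma_c$. Then $E_2\varphi$ has Cauchy data $h$, and $\supp\varphi$ can be made
to lie in any given neighborhood of $\supp h$.

Two sources in $V$ with the same data $h$ have the same image under $R$. So we
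can define
\[
A_ch=(R\varphi)\circ\Phi^{-1}|_{\Sigma_c\cap V}.
\]
By \eqref{point}, $\supp A_ch\subset\supp h$. Peetre's theorem \cite{Pe} shows
that $A_c$ is locally a differential operator. By Step 2 it is locally bounded
from $H^1\times L^2$ to $H^1$. Testing on rapidly oscillating data, we find that
$A_ch$ is a function times $h_0$. Therefore there is a function $\kappa$ such
that
\begin{equation}\label{multiplier}
R\varphi=\kappa\,\Phi^*E_2\varphi\quad\text{near }x_0
\end{equation}
for all $\varphi$ supported close enough to $\Phi(x_0)$. We can choose such a
$\varphi$, with arbitrarily small support, so that $E_2\varphi(\Phi(x_0))\ne0$.
Hence $\kappa$ is a well defined smooth function on $D_1\setminus\mu$. By
\eqref{R-on-X} it equals $1$ near $\mu^\circ$, so it extends smoothly to $D_1$.

Every $2$-jet at $\Phi(x_0)$ that is annihilated by $P_2$ is the jet of some
$E_2\varphi$ as in \eqref{multiplier}. Since $P_1R\varphi=0$, there is a function
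$\lambda$, equal to $1$ near $\mu^\circ$, such that
\[
P_1(\kappa\,\Phi^*u)=\lambda\,\Phi^*P_2u\qquad\text{for all }u\in C^\infty(D_2).
\]
The choice $u=1$ gives $P_1\kappa=0$, so $\kappa=1$ by Lemma \ref{ucp}. Comparing
principal symbols, we see that $\lambda$ is smooth and positive and that
$\Phi^*g_2=\lambda g_1$. Finally,
\[
\lambda\,\Box_{\lambda g_1}u=\Box_{g_1}u+\tfrac{n-1}{2}\,g_1^{-1}(d\log\lambda,du).
\]
Thus $d\lambda=0$, and $\lambda=1$.
\end{proof}

If $F$ maps the timelike Killing field of $U_1$ to that of $U_2$, then
\eqref{bound} follows at once from \eqref{E-equal} and \eqref{energy-2}. The next
lemma handles the general case. It concerns a single spacetime.

\begin{lem}\label{symmetries}
Let $\nu$ be an arc in an admissible set, $D=D(\nu)$, and let $X_0$ be a
connected open set with $\nu^\circ\subset X_0\subset D$. Let $\fh$ be the space
of Killing fields $Y$ on $X_0$ such that $B(Yf,h)=-B(f,Yh)$ for all
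$f,h\in C_0^\infty(X_0)$. Then, for such $f,h$ and $Y,Y_1,\dots,Y_k\in\fh$,
\begin{align}
|B(f,Yh)|&\lesssim\|f\|_0\|h\|_0,\label{form-bound}\\
\|Y_1\cdots Y_kf\|_0&\lesssim\|f\|_k.\label{word-bound}
\end{align}
\end{lem}

\begin{proof}
The space $\fh$ is a finite dimensional Lie algebra. Differentiating in the flow
parameter shows that the local flows of its elements preserve $B$. Let $\fe$ be
the Lie algebra of Killing fields on $D$. By Lemma \ref{energy}, restriction
identifies $\fe$ with a subalgebra of $\fh$. It contains the timelike field $K$
of the admissible set.

\emph{Step 1: if $Y\in\fh$ and $[K,Y]\in\fe$, then $Y\in\fe$.} Let
$\nu'\subset\nu^\circ$ be a subarc and $X'\Subset X_0$ a neighborhood of it. For
small $s$ the flow $\psi_s$ of $Y$ maps $X'$ into a fixed compact subset of
$X_0$. For $f\in C_0^\infty(X')$ put $f_s=(\psi_s)_*f$, so that
$\pr_sf_s=-Yf_s$. By \eqref{energy-2},
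\[
e(s):=\sum_{i=0}^k(-1)^iB(f_s,K^{2i+1}f_s)\simeq\|f_s\|_k^2 .
\]
Since $Y$ is skew with respect to $B$,
\[
e'(s)=\sum_{i=0}^k(-1)^iB(f_s,[Y,K^{2i+1}]f_s).
\]
Each commutator is a sum of products of $2i+1$ elements of $\fe$. Move the first
$i$ factors to the first argument of $B$ and use \eqref{energy-1}. This gives
$|e'(s)|\lesssim e(s)$, and so $\|f\|_k\lesssim\|f_s\|_k$ by Gronwall's
inequality.

We can therefore apply Lemma \ref{bounded}, with $M_1=M_2$ and $F=\psi_s$. It
yields isometries $\Phi_s:D(\nu')\to D(\psi_s\nu')$ which equal $\psi_s$ near the
interior of $\nu'$. An isometry on a connected set is recovered from its $1$-jet
at one point by successive exponential maps, so $\Phi_s$ depends smoothly on $s$.
Thus $\pr_s\Phi_s|_{s=0}$ is a Killing field on $D(\nu')$ that equals $Y$ near
the interior of $\nu'$. As $\nu'$ grows, these fields are compatible and define a
Killing field on $D$. It equals $Y$ on $X_0$, because $X_0$ is connected.

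\emph{Step 2: proof of \eqref{form-bound}.} By Step 1, the map induced by $\ad K$
on $\fh/\fe$ is injective. It is therefore surjective, which means that
$\fh=[\fh,K]+\fe$. Consequently
\[
\fh\times\fe\ni(Y,Z)\mapsto e^{\ad Y}(K+Z)\in\fh
\]
is a submersion at $(0,0)$. So every $A\in\fh$ close to $K$ has this form with
$Y$ and $Z$ small.

Fix a compact set $C\subset X_0$, a compact neighborhood $C'\subset X_0$ of $C$,
and a subarc $\nu'\subset\nu^\circ$ with $C'\subset D(\nu')$. If $A$ is close
enough to $K$, then the time one flow $\psi$ of $Y$ maps $C$ into $C'$, and $K+Z$
is future directed and timelike on $D(\nu')\Subset D$. Near $C$ we have
$A=\psi^*(K+Z)$. For $f$ supported in $C$, Lemma \ref{energy} gives
\[
B(f,Af)=B\big(\psi_*f,(K+Z)\psi_*f\big)\ge0 .
\]
Now let $Y\in\fh$ be arbitrary and take $A=K\pm\epsilon Y$ with $\epsilon$ small.
We obtain $|B(f,Yf)|\le\epsilon^{-1}B(f,Kf)\lesssim\|f\|_0^2$. The form
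$(f,h)\mapsto B(f,Yh)$ is symmetric, so \eqref{form-bound} follows by
polarization.

\emph{Step 3: proof of \eqref{word-bound}.} This is a commutator argument of
Nelson's type, see \cite[Section X.5]{RS}. We use induction on $k$, the case
$k=0$ being trivial. Write $w=Y_1\cdots Y_k$. Then
\[
\|wf\|_0^2\lesssim B(wf,Kwf)=B(wf,wKf)+B(wf,[K,w]f).
\]
The right side is a sum of terms $B(wf,Yw'f')$, where $Y\in\fh$, $w'$ is a
product of $k-1$ elements of $\fh$, and $f'$ is $f$ or $Kf$. By
\eqref{form-bound} and the induction hypothesis, each term is
$\lesssim\|wf\|_0\|f'\|_{k-1}\lesssim\|wf\|_0\|f\|_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local-prop}]
Let $K_1$ be the timelike Killing field of $U_1$, and put $Y=F_*K_1$ on $F(X)$.
By \eqref{E-equal}, $F$ identifies $B_1$ with $B_2$ on sources in $X$. Hence $Y$
belongs to the algebra $\fh$ associated with $M_2$, $\bar\mu$ and $X_0=F(X)$.
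Using \eqref{energy-2} in $M_1$ and Lemma \ref{symmetries} in $M_2$, we get
\[
\|f\|_k^2\lesssim\sum_{i=0}^kB_1(K_1^if,K_1^{i+1}f)
=\sum_{i=0}^kB_2(Y^iF_*f,Y^{i+1}F_*f)\lesssim\|F_*f\|_k^2 .
\]
This is \eqref{bound}, and Lemma \ref{bounded} applies.
\end{proof}

\section{Interior determination}\label{inner}

We now move the data into the region where the metric has just been found. A
\emph{matching} is a pair $(O,F)$, where $O\subset M_1$ is open and $F:O\to M_2$
is a time orientation preserving isometric embedding such that
\begin{equation}\label{matching}
F^*G_2^+F_*f=G_1^+f\quad\text{in }O,\qquad f\in C_0^\infty(O).
\end{equation}
By transposition, \eqref{matching} then holds for $G^-$ and $E$ as well, and for
distributions $f$ with compact support in $O$.

\begin{prop}\label{interior-prop}
Let $(O,F)$ be a matching and $\mu$ an arc in $O$. Suppose that $\mu$ and
$F\circ\mu$ lie in admissible subsets of $M_1$ and $M_2$. Then $F$ extends to a
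matching on $O\cup D(\mu)$.
\end{prop}

The proof follows \cite[Lemma 3.1]{CNO}: we continue in the receiver variable,
transpose, and continue again. Point sources are used so that the same argument
shows that the new isometry is consistent with the old one.

\begin{proof}
Proposition \ref{local-prop} gives an isometry $\Phi:D_1\to D_2$, where
$D_1=D(\mu)$ and $D_2=D(F\circ\mu)$, which equals $F$ near $\mu^\circ$. For
$y\in O$ consider the distributions
\[
w^\pm=G_1^\pm\delta_y-\Phi^*G_2^\pm\delta_{F(y)}\quad\text{in }D_1 .
\]
They vanish near $\mu^\circ$ by \eqref{matching}, and
$P_1w^\pm=\delta_y-\Phi^*\delta_{F(y)}$ in $D_1$. By Lemma \ref{ucp}, $w^\pm=0$.
In particular $\delta_y=\Phi^*\delta_{F(y)}$ in $D_1$. This says that $y\in D_1$
if and only if $F(y)\in D_2$, and that $F(y)=\Phi(y)$ in that case. So $F$ and
$\Phi$ combine to an injective map $\tilde F$ on $\tilde O=O\cup D_1$, which is a
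time orientation preserving isometric embedding.

We now know that $G_1^-\delta_y=\tilde F^*G_2^-\delta_{\tilde F(y)}$ in
$\tilde O$ for every $y\in O$. Pairing with $f\in C_0^\infty(\tilde O)$ shows
that
\[
w=G_1^+f-\tilde F^*G_2^+\tilde F_*f
\]
vanishes in $O$. As $P_1w=0$ in $D_1$, Lemma \ref{ucp} gives $w=0$ in $D_1$ too.
Hence $(\tilde O,\tilde F)$ is a matching.
\end{proof}

\section{Proofs of Theorem \ref{main-thm} and Theorem \ref{thm-bh}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
For $f\in C_0^\infty(W_1)$ we have $L_{W_1}P_1f=f$. By \eqref{data},
$L_{W_2}\iota_*P_1f=\iota_*f$, and applying $P_2$ gives
$\iota_*P_1f=P_2\iota_*f$. So $\iota$ is an isometry. It preserves time
orientation. Otherwise, for $f$ with very small support, \eqref{data} and the
support property of $G^+$ would give a compactly supported solution of $P_1u=f$,
which is impossible when $\int f\,dV\neq0$. Thus $(W_1,\iota)$ is a matching. By
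Zorn's lemma it has a maximal extension $(O,F)$.

Let $\mu_s:[0,1]\to M_1$, $0\le s\le1$, be a smooth family of arcs from $a$ to
$b$ with $\mu_0\subset O$. We claim that all of them lie in $O$. If not, let
$s_0>0$ be the first parameter for which this fails, and choose
$p_1=\mu_{s_0}(\tau)\notin O$. Note that $0<\tau<1$.

For $s<s_0$ the arcs $F\circ\mu_s$ lie in the compact set
$J^+(F(a))\cap J^-(F(b))$. Their lengths in an auxiliary Riemannian metric are
uniformly bounded, and hence so is parallel transport along them. Parallel
transport along $\mu_s$ and its inverse are uniformly bounded too. Since $dF$
intertwines these transports and $dF_a$ is fixed, $dF$ is bounded along the arcs
$\mu_s$, uniformly for $s<s_0$. So the curves $F\circ\mu_s$ are uniformly
Lipschitz.

Choose a sequence $s_i\uparrow s_0$ such that $F(\mu_{s_i}(\tau))$ converges to a
point $p_2\in M_2$. Let $U_j$ be an admissible neighborhood of $p_j$. There is
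$\delta>0$ such that, for large $i$, the arc
$\mu=\mu_{s_i}|_{[\tau-\delta,\tau+\delta]}$ lies in $U_1$ and $F\circ\mu$ lies
in $U_2$. Also $p_1\in D(\mu)$ for large $i$, because the relation $\ll$ is open.
Proposition \ref{interior-prop} then extends the matching to a set containing
$p_1$. This contradicts maximality and proves the claim.

By induction, $\env(W_1)\subset O$. Since $F$ maps families of arcs to families
of arcs, $F(\env(W_1))\subset\env(W_2)$. The pair $(F(O),F^{-1})$ is a maximal
matching with the roles of the spacetimes exchanged, so the reverse inclusion
holds as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bh}]
A spacetime with timelike symmetry orbits is locally stationary. We show that if
$W$ contains a stationary observer, then $\env(W)=M$.

For $K\in\fk$, the function $g(K,K)$ is invariant under the flows of all elements
of $\fk$, because these commute with $K$. So every connected component $\Omega$
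of $\{g(K,K)<0\}$ is invariant under these flows. The components, for all
$K\in\fk$, form an open cover of $M$.

Suppose that such a component $\Omega$ contains a complete orbit of $K$ which
lies in $\env(W)$. We may take $K$ to be future directed on $\Omega$, and we
denote its flow by $\phi_t$. Given $x\in\Omega$, choose a smooth path
$c:[0,1]\to\Omega$ from a point of that orbit to $x$. Choose also a smooth
function $\theta:[-1,1]\to[0,1]$ with $\theta(\pm1)=0$ and $\theta(0)=1$. Set
\begin{equation}
\mu_s(t)=\phi_t\big(c(s\,\theta(t/T))\big),\qquad |t|\le T,\quad 0\le s\le1 .
\end{equation}
The velocity of $\mu_s$ is the image under the isometry $\phi_t$ of a vector
$K+O(1/T)$ based on the compact path $c$. For large $T$ these curves are
therefore arcs. They have fixed end points, $\mu_0\subset\env(W)$, and
$\mu_1(0)=x$. By compactness $\mu_0$ lies in some $W^{(k)}$, so $x\in\env(W)$.
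Hence $\Omega\subset\env(W)$.

This applies first to the component containing the stationary observer. If a
component $\Omega\subset\env(W)$ meets a component $\Omega'$ associated with
$K'$, then $\Omega\cap\Omega'$ contains a complete orbit of $K'$, and so
$\Omega'\subset\env(W)$. Since $M$ is connected, every component can be reached
by a finite chain of overlapping ones. Thus $\env(W)=M$, and (i) follows from
Theorem \ref{main-thm}.

Arcs are compact, so induction on $k$ gives $W_1^{(k)}=\bigcup_NV_N^{(k)}$.
Therefore the increasing open sets $\env(V_N)$ cover $M_1$, and one of them
contains $C$. Theorem \ref{main-thm}, applied to $V_N$ and $\iota(V_N)$, gives
(ii).
\end{proof}

\appendix

\section{Facts from Lorentzian geometry}\label{app}

The following standard facts are used above without further reference; see
\cite{ON}, \cite{BGP}. Here $M$ is globally hyperbolic.

\begin{enumerate}
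\item The chronological relation is open, the causal relation is closed, and the
sets $J^+(a)\cap J^-(b)$ are compact. If a piecewise smooth causal curve from $a$
to $b$ is not an unbroken null geodesic, up to parametrization, then $a\ll b$.

\item A set is causally convex if it contains every causal curve whose end points
it contains. Every point has arbitrarily small open causally convex
neighborhoods. If such a set lies in a convex normal neighborhood, two of its
points are chronologically (respectively, causally) related exactly when the
geodesic joining them there is timelike (respectively, causal).

\item Open causally convex sets are globally hyperbolic. Examples are the sets
$I(a,b)$ and the domains of dependence of acausal spacelike hypersurfaces.

\item There is a smooth function with timelike gradient whose level sets are
Cauchy hypersurfaces. Consequently, causal curves contained in a fixed compact
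set have uniformly bounded length in any Riemannian metric.

\item On a connected open set, a local isometry or a Killing field is determined
by its $1$-jet at one point. In particular, the Killing fields on such a set form
a finite dimensional Lie algebra.
\end{enumerate}

\end{document}
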